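\documentclass[11pt, reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{claim}[thm]{Claim}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem*{exmp*}{Examples}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\DeclareMathOperator{\Homeo}{Homeo}
\DeclareMathOperator{\Stab}{Stab}
\DeclareMathOperator{\Conf}{Conf}
\DeclareMathOperator{\Map}{Map}
\DeclareMathOperator{\Emb}{Emb}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\mesh}{mesh}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\Fin}{\mathrm{Fin}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\para}[1]{\medskip\noindent\textbf{#1.}}

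\title[Actions of homeomorphism groups]{A classification of finite-dimensional actions of homeomorphism groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We classify all actions of $\Homeo_0(M)$, for $M$ a closed manifold of dimension at least two, on finite-dimensional, locally compact, separable metrizable spaces. This solves the orbit gluing problem of Chen and Mann for these groups, with no restriction on $\pi_1(M)$ or on the dimension of the target. When $\dim(M)\geq 3$, every action is built by one formula from a power of the universal cover of $M$ and an action of a countable monoid. It follows that actions extend to continuous self-maps of $M$ when $M$ is simply connected, and that the homeomorphism group of an inessential manifold cannot act on an essential one.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed, connected topological manifold with fundamental group $\pi$ and universal cover $\tilde M$, and let $\Homeo_0(M)$ be the identity component of its homeomorphism group. Chen and Mann \cite{CM} proved that when this group acts on a finite-dimensional space, each orbit is a point or a cover of a configuration space $\Conf_k(M)$. They posed the problem of determining how such orbits can be glued together. We solve this problem, and so obtain a complete list of actions.

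Call a compact metrizable space of finite covering dimension a \emph{compactum}. Let $A=\pi\times\{1,\dots,n\}$, and let $\T_n$ be the monoid of all $\pi$-equivariant maps $A\to A$. It is the wreath product of $\pi$ with the monoid of self-maps of $\{1,\dots,n\}$, and it acts on $\tilde M^n=\Map_\pi(A,\tilde M)$ by precomposition. If $\T_n$ acts by continuous maps on a space $Y$, put
\[
\tilde M^n\times_{\T_n}Y=(\tilde M^n\times Y)\,/\,\big((a\alpha,y)\sim(a,\alpha y)\big).
\]

\begin{thm}\label{thm:formula}
Suppose $\dim(M)\geq3$ and $\Homeo_0(M)$ acts on a compactum $X$, for instance a closed manifold. Take $n\geq2$ with $\dim(X)<(n+1)\dim(M)$. Then there is a compactum $Y$ with an action of $\T_n$ such that
\[
X\cong \tilde M^n\times_{\T_n}Y,
\]
and the action on $X$ is induced by lifting homeomorphisms to $\tilde M$.
\end{thm}

The formula makes sense with other spaces in place of $M$. This gives obstructions to actions on manifolds that hold in every dimension. Recall that a closed manifold is \emph{inessential} \cite{Gromov} if its classifying map to $K(\pi_1,1)$ can be deformed into a skeleton of smaller dimension.

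\begin{thm}\label{thm:essential}
Suppose $M$ is inessential, $\dim(M)\geq3$, and $\Homeo_0(M)$ acts nontrivially on a connected manifold $N$. Then the set of global fixed points is nowhere dense. If $N$ is closed, then $N$ is inessential.
\end{thm}

\subsection{History and motivating questions}
Rubin \cite{Rubin} and Ghys \cite{Ghys} asked what an embedding of one transformation group in another implies about the underlying spaces. Hurtado \cite{Hurtado} proved that homomorphisms between smooth diffeomorphism groups of closed manifolds are continuous, and suggested that they all come from configuration spaces. Mann \cite{Mann} proved automatic continuity for homeomorphism groups, and Militon \cite{Militon} classified the actions of $\Homeo_0(S^1)$ on the torus and the closed annulus.

Besides classifying orbits, Chen and Mann solved the gluing problem in two cases: actions of $\Homeo_0(S^1)$ on surfaces, and fixed point free actions on a manifold $N$ with $\dim(N)<2\dim(M)$, where $N$ is a flat bundle over $M$. Under additional hypotheses on $M$, fixed points in this range were treated in \cite{CM} and by Chen \cite{Chen}. Kupers \cite{Kupers} used the orbit classification to show that homeomorphisms do not act on the Fulton--MacPherson compactification of a configuration space.

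The bound $\dim(N)<2\dim(M)$ allows only one-point configurations. Beyond it, the points of a configuration can collide, and any of them can disappear in a limit. If $\pi$ is infinite, orbits can also be noncompact covers that accumulate on one another.

\subsection{Results}
An \emph{action} means an abstract homomorphism to a homeomorphism group, with no continuity assumed. Its \emph{degree} is the largest $k$ such that some orbit is a cover of $\Conf_k(M)$. Manifolds have no boundary unless we say otherwise.

Let $E\subset\pi$ be the image of the evaluation map $\pi_1(\Homeo_0(M))\to\pi$. It is central, so left multiplication on $A$ embeds it in $\T_n$. An isotopy from the identity to $g$ determines a lift of $g$ to $\tilde M$, and different isotopies give lifts differing by $E$. So $\Homeo_0(M)$ acts on $\tilde M^n\times_{\T_n}Y$ whenever $E$ acts trivially on $Y$. The full form of Theorem \ref{thm:formula} says that $Y$ is unique and is subject to no other condition.

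\begin{thm}[Classification Theorem]\label{thm:classification}
Let $\dim(M)\geq3$ and $n\geq2$. The construction $Y\mapsto\tilde M^n\times_{\T_n}Y$ is an equivalence between the following categories, whose morphisms are equivariant continuous maps:
\begin{enumerate}
\item compacta with an action of $\T_n$ in which $E$ acts trivially;
\item compacta with an action of $\Homeo_0(M)$ of degree at most $n$.
\end{enumerate}
Global fixed points of $\Homeo_0(M)$ correspond to points of $Y$ fixed by $\T_n$.
\end{thm}

This resembles Schur--Weyl duality, with $\tilde M^n$ as the tensor power and $\T_n$ as the symmetric group. By one-point compactification it also covers open manifolds, and all finite-dimensional locally compact separable metrizable spaces: their actions correspond to compacta $Y$ with a chosen fixed point.

\begin{exmp*}
The finite set $Y=\{1,\dots,n\}^n$ gives $M^n$, and its quotient by permutations of the coordinates gives the symmetric product. A flat bundle with fiber $Z$ comes from $n$ disjoint copies of $Z$, and the join $M*M$ comes from a complete bipartite graph. If $M$ is hyperbolic, the action on the closed ball $\tilde M\cup\partial\tilde M$ comes from $n$ copies of $\pi$ that share one sphere at infinity.
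\end{exmp*}

For surfaces, points braid as well as collide. In Section \ref{sec:general} we define a category $\C_M$ whose objects are the finite subsets of $M$, and whose morphisms are isotopy classes of motions that may end in collisions. The following statement includes surfaces. Polynomial functors are defined in Definition \ref{def:poly}.

\begin{thm}\label{thm:general}
Let $\dim(M)\geq2$. The category of compacta with an action of $\Homeo_0(M)$ is equivalent to the category of polynomial functors on $\C_M$. The equivalence preserves degree.
\end{thm}

\para{Application I: Changing the manifold}
The first category in Theorem \ref{thm:classification} depends only on $\pi$ and $E$.

\begin{cor}\label{cor:change}
Let $M$ and $M'$ be closed, connected manifolds, each of dimension at least $3$.
\begin{enumerate}
\item If the pairs $(\pi,E)$ of $M$ and $M'$ are isomorphic, then $\Homeo_0(M)$ and $\Homeo_0(M')$ have equivalent categories of actions on compacta.
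\item Every action of $\Homeo_0(M)$ on a compactum is induced by a continuous action of the monoid of all $\pi$-equivariant continuous maps $\tilde M\to\tilde M$. In particular, if $M$ is simply connected, the action extends to $\Homeo(M)$ and to all continuous maps $M\to M$.
\end{enumerate}
\end{cor}

\para{Application II: Minimal sets}
The flat bundle theorem of \cite{CM} fails in high dimensions, but it remains true for minimal sets.

\begin{cor}\label{cor:minimal}
Let $\dim(M)\geq2$. A compactum on which $\Homeo_0(M)$ acts minimally is either a point or a flat bundle $\tilde M\times_\pi Z$, where $\pi/E$ acts minimally on $Z$.
\end{cor}

\para{Application III: Obstructions to actions on manifolds}
Theorem \ref{thm:essential} applies to all simply connected manifolds and all products $M'\times S^2$ of dimension at least $3$. For such $M$, the group $\Homeo_0(M)$ has no nontrivial action on a closed aspherical manifold, and no nontrivial compactly supported action on any $\R^d$. These statements parallel theorems of Newman \cite{Newman} and Browder--Hsiang \cite{BH} on compact Lie groups. Some hypothesis on $M$ is necessary. If $M$ is hyperbolic, the action on the closed ball above fixes the boundary, so its suspensions can be inserted into every manifold of dimension at least $\dim(M)$.

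\para{Methods and limitations}
Realizing a functor of finite degree as a quotient of $L^n\times F(n)$ is a classical idea \cite{Segal,Shchepin,Basmanov}. Describing objects over the space of finite subsets by collision maps is familiar from factorization homology \cite[\S5.5]{Lurie}. Our point is that an arbitrary group action produces such a functor and is recovered from it.

We do not decide which $Y$ give manifolds. Nor do we treat diffeomorphism groups: the proof uses that a homeomorphism supported in small disjoint balls is close to the identity, and this fails in the $C^1$ topology.

\para{Structure of the paper}
\begin{itemize}
\item Section \ref{sec:realization} builds a compact space from a polynomial functor.
\item Section \ref{sec:general} proves Theorem \ref{thm:general}.
\item Section \ref{sec:monoid} computes $\C_M$ and proves Theorems \ref{thm:formula} and \ref{thm:classification}.
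\item Section \ref{sec:apps} proves Corollaries \ref{cor:change} and \ref{cor:minimal}.
\item Section \ref{sec:essential} proves Theorem \ref{thm:essential}.
\end{itemize}

\section{Polynomial functors and their realizations}\label{sec:realization}

\subsection{Collision categories}
Let $L$ be a compact metric space with a fixed basis of connected open sets, called \emph{balls}. A \emph{multiball} is a union of finitely many pairwise disjoint balls, possibly none. Its \emph{mesh} is the largest diameter of these balls. A \emph{center} of a multiball is a subset with exactly one point in each ball.

\begin{defn}
A \emph{collision category} on $L$ is a category whose objects are the finite subsets of $L$, together with a morphism $c^B_{S,T}:S\to T$ for each multiball $B$, center $T$ of $B$, and finite set $S\subset B$. We require that $c^B_{T,T}=\id$, and that
\begin{equation}\label{eq:transitive}
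c^B_{T',T}\circ c^{B'}_{S,T'}=c^B_{S,T}
\end{equation}
whenever $S\subset B'\subset B$ and $T'$ is a center of the multiball $B'$.
\end{defn}

We record some special cases of \eqref{eq:transitive}. The morphism $c^B_{S,T}$ does not change when $B$ is replaced by a smaller multiball with center $T$ that contains $S$. For $S\subset T$ it is therefore independent of $B$, and we call it the \emph{inclusion}. Precomposing $c^B_{S,T}$ with the inclusion of $S'\subset S$ gives $c^B_{S',T}$. If $S$ lies in a union $B'$ of components of $B$, then $c^B_{S,T}$ is $c^{B'}_{S,T\cap B'}$ followed by an inclusion. Finally, if $S$ is also a center of $B$, then $c^B_{S,T}$ is an isomorphism.

\begin{defn}\label{def:poly}
A functor $F$ from a collision category to compacta and continuous maps is \emph{polynomial of degree at most $n$} if
\begin{enumerate}
\item inclusions induce injections, and $F(S)\cap F(T)=F(S\cap T)$ inside $F(S\cup T)$;
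\item each $F(T)$ is the union of the $F(S)$ with $S\subset T$ and $|S|\leq n$.
\end{enumerate}
Morphisms between polynomial functors are natural transformations.
\end{defn}

\subsection{The realization}
Let $F$ be polynomial, and let $|F|$ be the union of the sets $F(S)$ along inclusions. Each $x\in|F|$ lies in $F(S)$ for a smallest $S$, its \emph{support}. The collision morphisms assemble to a map $c^B_T$ from $\{x:\supp x\subset B\}$ to $F(T)$, which does not increase the size of supports.

\begin{defn}
A sequence $x_j$ \emph{collapses to $x\in F(T)$ along $T$} if every neighborhood of $T$ contains $\supp x_j$ for large $j$, and $c_T(x_j)\to x$ in $F(T)$. Here $c_T$ means $c_T^B$ for a multiball $B$ with center $T$. Two choices of $B$ give the same value for large $j$.
\end{defn}

Supports have bounded size, and each $F(T)$ is compact. So every sequence has a subsequence that collapses along the Hausdorff limit of its supports.

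\begin{lem}\label{lem:closed}
If $x_j$ collapses to $x$ along $T$, and all $x_j$ are supported in a closed set $K$, then $x_j$ collapses to $x$ along $T\cap K$.
\end{lem}

\begin{proof}
Choose $B$ so that its balls around the points of $T-K$ miss $K$. For large $j$ we have $c_T(x_j)=c_{T\cap K}(x_j)$, and $F(T\cap K)$ is a closed subspace of $F(T)$.
\end{proof}

\begin{prop}\label{prop:realization}
There is a compact metrizable topology on $|F|$ in which a sequence that collapses to $x$ converges to $x$.
\end{prop}

\begin{proof}
Fix a countable basis of balls. For each multiball $B$ made from them, fix a center $T_B$ and a countable basis of $F(T_B)$. Consider the countably many sets
\[
[K,B,V]=\{x:\supp x\subset K,\ c^B_{T_B}(x)\in V\},
\]
where $K\subset B$ is a finite union of closures of basic balls and $V$ is the closure of a basic open subset of $F(T_B)$. Give $|F|$ the topology generated by their complements.

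Suppose $x_j$ collapses to $x$ along $T$. If a subsequence lies in $[K,B,V]$, then along it we may assume $T\subset K$, by Lemma \ref{lem:closed}. By \eqref{eq:transitive},
\begin{equation}\label{eq:limit}
c^B_{T_B}(x)=\lim c^B_{T_B}c_T(x_j)=\lim c^B_{T_B}(x_j),
\end{equation}
so $x\in[K,B,V]$. This shows that $x_j\to x$.

Suppose this sequence also converges to $x'$. Fix one of our multiballs $B$ that has $T$ as a center. Equation \eqref{eq:limit} holds for this $B$. So $[K,B,V]$ contains $x_j$ for large $j$ whenever $K$ is a neighborhood of $T$ and $V$ is a neighborhood of $c^B_{T_B}(x)$. It therefore contains $x'$. Shrinking $K$ and $V$ gives $x'\in F(T)$ and $c^B_{T_B}(x')=c^B_{T_B}(x)$. As $c^B_{T,T_B}$ is an isomorphism, $x'=x$.

Every sequence has a collapsing subsequence, so $|F|$ is sequentially compact and limits are unique. Being second countable, it is compact and Hausdorff, hence metrizable.
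\end{proof}

We call $|F|$ the \emph{realization} of $F$. Each $F(T)$ is a subspace of it. Since every convergent sequence has a subsequence collapsing to its limit, continuity of a map on $|F|$ can be tested on collapsing sequences.

Let $|F|_k$ be the set of points with support of size $k$, and let $F(T)^\circ\subset F(T)$ be the open set of points with support exactly $T$.

\begin{lem}\label{lem:strata}
The set $|F|_0\cup\dots\cup|F|_k$ is closed, and $\supp:|F|_k\to\Conf_k(L)$ is locally trivial with fibers $F(T)^\circ$. Moreover,
\begin{equation}\label{eq:dimension}
\dim\big(|F|-F(\emptyset)\big)\leq\sup_T\big(|T|\dim L+\dim F(T)^\circ\big),
\end{equation}
where $T$ ranges over nonempty sets with $F(T)^\circ\neq\emptyset$. Equality holds if $L$ is a manifold.
\end{lem}

\begin{proof}
Suppose $x_j\to x$ and $|\supp x_j|\leq k$. Any subsequence has a further subsequence that collapses to $x$ along the Hausdorff limit $S$ of its supports. Then $|S|\leq k$ and $\supp x\subset S$, which proves the first assertion. If $x\in|F|_k$, then $S=\supp x$. So convergence in $|F|_k$ means that $\supp x_j\to S$ and $c_S(x_j)\to x$.

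Let $B=B_1\cup\dots\cup B_k$ have center $T$. By this description and \eqref{eq:transitive}, the bijection $x\mapsto(\supp x,c_T^B(x))$ identifies the part of $|F|_k$ over $B_1\times\dots\times B_k$ homeomorphically with $B_1\times\dots\times B_k\times F(T)^\circ$. The product and countable sum theorems for dimension now give \eqref{eq:dimension}. For manifolds, equality follows from Hurewicz's formula $\dim(Z\times[0,1])=\dim Z+1$ for nonempty compacta \cite{Hurewicz}.
\end{proof}

\section{Classification of actions by functors}\label{sec:general}

From now on $m=\dim(M)\geq2$ and $G=\Homeo_0(M)$. Fix a metric on $M$. Balls are open subsets homeomorphic to $\R^m$. The group $G$ is locally path connected \cite{EK}. For finite $S$, restriction $G\to\Emb(S,M)$ is a fiber bundle, and a path of embeddings of $S$ in an open set $U$ is induced by an isotopy compactly supported in $U$. Let $H_S$ be the path component of the identity in $\Stab(S)$. A finite set preserved by all isotopies supported in $M-S$ is contained in $S$.

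\subsection{The collision category of a manifold}
Write $G(S,B)=\{g\in G:g(S)\subset B\}$.

\begin{lem}\label{lem:nested}
If $B'\subset B$ are multiballs with a common center $T$, then $G(S,B')\subset G(S,B)$ induces a bijection on path components.
\end{lem}

\begin{proof}
Choose coordinates on each ball of $B$ with the point of $T$ at the origin, and let $B_r$ be the union of the round balls of radius $r$. A radial isotopy compactly supported in $B$ pushes any point or path of $G(S,B)$ into $G(S,B_r)$, and keeps elements of $G(S,B_r)$ there. So the lemma holds for $B_r\subset B$, and likewise for $B'_s\subset B'$. Choose $B'_s\subset B_r\subset B'\subset B$. The middle inclusion is then surjective and injective on path components, and the lemma follows.
\end{proof}

\begin{defn}
A morphism $\alpha:S\to T$ of $\C_M$ is a choice of path component $\alpha_B$ of $G(S,B)$ for each multiball $B$ with center $T$, compatible with shrinking $B$. By Lemma \ref{lem:nested}, any one of these components determines $\alpha$. Given $\beta:T\to T'$ and $h\in\beta_{B'}$, choose $B$ with $h(B)\subset B'$ and $g\in\alpha_B$, and let $\beta\alpha$ be the component of $hg$ in $G(S,B')$. The morphism $c^B_{S,T}$ is the component of the identity in $G(S,B)$.
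\end{defn}

Composition is well defined: if $h$ is moved along a path $h_t$ in $G(T,B')$, we can take $B$ so small that $h_t(B)\subset B'$ for all $t$. Associativity and \eqref{eq:transitive} are immediate. Each $g\in G$ defines an isomorphism $[g]:S\to g(S)$ that commutes with inclusions, and
\begin{equation}\label{eq:factor}
\alpha=c^B_{g(S),T}\circ[g]\qquad\text{for all }g\in\alpha_B.
\end{equation}

\subsection{From functors to actions}

\begin{prop}\label{prop:toaction}
Let $F$ be a polynomial functor on $\C_M$. Then $|F|$ is a compactum, and $gx=F([g])x$ defines a continuous action of $G$ on it. The fixed set of $H_S$ is $F(S)$. For $\alpha:S\to T$ and $x\in F(S)$,
\begin{equation}\label{eq:recover}
F(\alpha)x=\lim g_jx\qquad\text{whenever }g_j\in\alpha_{B_j}\text{ and }\mesh B_j\to0.
\end{equation}
\end{prop}

\begin{proof}
Sets of the same size are isomorphic in $\C_M$, so $|F|$ has finite dimension by \eqref{eq:dimension}.

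Suppose $g_j\to g$ and $x_j$ collapses to $x$ along $T$. Put $S_j=\supp x_j$, and let $B'$ have center $g(T)$. The sets $g_j(S_j)$ approach $g(T)$. The morphisms $c_{g(T)}\circ[g_j]$ and $[g]\circ c_T$ from $S_j$ to $g(T)$ are the components of $g_j$ and of $g$ in $G(S_j,B')$. They agree for large $j$, as $G$ is locally path connected. Thus $g_jx_j$ collapses to $gx$, and the action is continuous.

If $g\in H_S$, then $[g]=\id_S$, so $g$ fixes $F(S)$. Conversely, if $H_S$ fixes $x$ then it preserves $\supp x$, so $\supp x\subset S$. Finally, the sequence in \eqref{eq:recover} collapses to $F(\alpha)x$ along $T$, by \eqref{eq:factor}.
\end{proof}

\subsection{From actions to functors}
We use two known results.

\begin{thm}[Mann \cite{Mann}]\label{thm:ac}
Every homomorphism from $G$ to a separable topological group is continuous.
\end{thm}

\begin{thm}[Chen--Mann {\cite[\S2]{CM}}]\label{thm:small}
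Let $H\subset G$ be a closed subgroup. Suppose that for some $d$ there is no continuous map from a $d$-disc to $G$ whose projection to $G/H$ is injective. Then $H_S\subset H\subset\Stab(S)$ for some finite set $S\subset M$.
\end{thm}

Let $G$ act on a compactum $X$ with metric $\rho$. The action is continuous by Theorem \ref{thm:ac}. Since $X$ contains no disc of dimension greater than $\dim X$, Theorem \ref{thm:small} applies to the stabilizer of each point $x$, and gives a finite set $S(x)$. A local section of $G\to\Emb(S(x),M)$ embeds a disc of dimension $m|S(x)|$ in the orbit of $x$, so
\begin{equation}\label{eq:degree}
m|S(x)|\leq\dim X.
\end{equation}
Let $F_X(S)$ be the fixed set of $H_S$. It is a compactum, and $F_X(S)=\{x:S(x)\subset S\}$.

Let $\omega(\delta)$ be the supremum of $\rho(hx,x)$ over all $x\in X$ and all $h\in G$ that move points of $M$ by at most $\delta$. Since $X$ is compact, $\omega(\delta)\to0$ as $\delta\to0$. The next estimate is what forces limits to exist at collisions.

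\begin{lem}[Collision estimate]\label{lem:collision}
If $x\in F_X(S)$, and $g_0,g_1$ lie in the same path component of $G(S,B)$, then $\rho(g_0x,g_1x)\leq\omega(\mesh B)$.
\end{lem}

\begin{proof}
Join them by a path $g_t$ in $G(S,B)$. There is an isotopy $h_t$ compactly supported in $B$, with $h_0=\id$ and $h_tg_0=g_t$ on $S$. Then $g_0^{-1}h_t^{-1}g_t$ is a path in $H_S$, so $g_1x=h_1g_0x$. The map $h_1$ preserves each ball of $B$, so it moves points by at most $\mesh B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:general}]
For $\alpha:S\to T$ and $x\in F_X(S)$, the sets $\alpha_B\cdot x$ are nested as $B$ shrinks, and their diameters tend to zero by Lemma \ref{lem:collision}. They converge to a point $\alpha x$ satisfying
\begin{equation}\label{eq:estimate}
\rho(\alpha x,gx)\leq\omega(\mesh B)\qquad\text{for all }g\in\alpha_B.
\end{equation}

\begin{claim}
The maps $x\mapsto\alpha x$ make $F_X$ a polynomial functor.
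\end{claim}

\begin{proof}[Proof of claim]
Each map is a uniform limit of continuous maps. An isotopy compactly supported in $M-T$ fixes $g(S)$ for $g\in\alpha_B$ once $B$ is small. So it fixes $gx$, and hence $\alpha x$. It follows that $S(\alpha x)\subset T$, that is, $\alpha x\in F_X(T)$.

Let $\beta:T\to T'$ and $h\in\beta_{B'}$. For small $B$ and $g\in\alpha_B$ we have $hg\in(\beta\alpha)_{B'}$. Applying \eqref{eq:estimate} and shrinking $B$ gives $\rho((\beta\alpha)x,h(\alpha x))\leq\omega(\mesh B')$. Shrinking $B'$ gives $(\beta\alpha)x=\beta(\alpha x)$.

By \eqref{eq:estimate}, inclusions act as inclusions and $[g]$ acts as $g$. The two conditions of Definition \ref{def:poly} follow from $F_X(S)=\{x:S(x)\subset S\}$ and \eqref{eq:degree}.
\end{proof}

Thus $|F_X|=X$ as $G$-sets, and $\supp x=S(x)$. Suppose $x_j$ collapses to $x$ along $T$. If $B$ has center $T$, then \eqref{eq:estimate} with $g=\id$ gives $\rho(c_T(x_j),x_j)\leq\omega(\mesh B)$ for large $j$. Hence $x_j\to x$ in $X$. So the identity $|F_X|\to X$ is continuous, and by compactness it is a homeomorphism.

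Conversely, Proposition \ref{prop:toaction} says that $F_{|F|}=F$. An equivariant continuous map preserves fixed sets and the limits \eqref{eq:recover}, so it restricts to a natural transformation. A natural transformation induces an equivariant map of realizations that preserves collapsing, and is therefore continuous. These constructions are mutually inverse. They preserve degree because $\supp x=S(x)$.
\end{proof}

\section{Computing the collision category}\label{sec:monoid}

\subsection{Surfaces}
Let $|S|=k$. By \cite[\S4]{CM}, $G/H_S$ is the regular cover of $\Conf_k(M)$ whose deck group $\Gamma_k$ is the quotient of $\pi_1(\Conf_k(M))$ by the image of $\pi_1(G)$. So $\C_M(S,T)$ is the set of components of the preimage of $\Conf_k(B)$ in this cover. The components of $\Conf_k(B)$ correspond to functions $\nu:T\to\Z_{\geq0}$ with sum $k$. When $M$ is a surface, the morphisms of type $\nu$ are therefore the cosets in $\Gamma_k$ of the image of the product of Artin braid groups $\prod_t \mathrm{Br}_{\nu(t)}$. Informally, a morphism is a surface braid followed by a collision, and braiding among the colliding points is forgotten.

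\subsection{Higher dimensions}
Let $\tilde L\to L$ be a principal $\pi$-cover, where $L$ is $M$ or a compact polyhedron. In a polyhedron, balls are the contractible open sets. Write $\tilde S$ for the preimage of $S\subset L$. Define a collision category $\D_L$ by
\[
\D_L(S,T)=\Map_\pi(\tilde S,\tilde T),
\]
where $c^B_{S,T}$ sends each point of $\tilde S$ to the point of $\tilde T$ in the same component of $\tilde B$. The central subgroup $E$ acts on morphisms.

\begin{lem}\label{lem:compute}
If $m\geq3$, then $\C_M=\D_M/E$ as collision categories.
\end{lem}

\begin{proof}
Given $g\in G(S,B)$, lift an isotopy from the identity to $g$. Its endpoint $\tilde g$ commutes with $\pi$ and is unique up to $E$. Send $g$ to the composite $\tilde S\xrightarrow{\tilde g}\tilde B\to\tilde T$. Modulo $E$, this is constant along paths, and it respects composition and collisions. We show that it is bijective on morphisms.

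Let $Q$ be the space of injective $\pi$-maps $\tilde S\to\tilde M$, a cover of $\Emb(S,M)$. Forgetting orbits one at a time presents $Q$ as an iterated fiber bundle whose fibers are complements of closed discrete subsets of $\tilde M$. Since $m\geq3$, it is connected and simply connected. For $\alpha:\tilde S\to\tilde T$, let $Q_\alpha\subset Q$ consist of the maps sending each $s$ into the component of $\tilde B$ that contains $\alpha(s)$. This is a product of ordered configuration spaces of balls, so it is nonempty and path connected.

A path in $Q$ from the inclusion to $Q_\alpha$ is induced by an isotopy, which proves surjectivity. For injectivity, suppose $\tilde g_0$ and $\tilde g_1$ both restrict to points of $Q_\alpha$. After an isotopy supported in $B$, they agree on $\tilde S$. Take a path from $g_0$ to $g_1$ in $G$ whose lift joins $\tilde g_0$ to $\tilde g_1$. It traces a loop in $Q$, which is null-homotopic. By homotopy lifting, $g_0$ and $g_1$ are joined by a path that is constant on $S$, and this path lies in $G(S,B)$.
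\end{proof}

Let $\Fin_\pi$ be the category of free $\pi$-sets with finitely many orbits. The number of orbits is the \emph{rank}. The functor $S\mapsto\tilde S$ is an equivalence $\D_M\to\Fin_\pi$ that matches subsets with $\pi$-subsets. So we may speak of polynomial functors on $\Fin_\pi$. Such a functor $F$ has a realization on every $\D_L$, which we denote by $F(\tilde L)$. As a set, it is the union of the $F(P)$ over $\pi$-subsets $P\subset\tilde L$ of finite rank.

\begin{lem}\label{lem:maps}
A continuous $\pi$-map $f:\tilde L\to\tilde L'$ induces a map $F(f):F(\tilde L)\to F(\tilde L')$, and $F(f)x$ is jointly continuous in $f$ and $x$. In particular, for $P\in\Fin_\pi$ the evaluation map
\[
\Map_\pi(P,\tilde L)\times F(P)\to F(\tilde L)
\]
is continuous.
\end{lem}

\begin{proof}
Define $F(f)$ on $F(P)$ using $f:P\to f(P)$. Suppose $f_j\to f$ uniformly on compact sets, and $x_j$ collapses to $x$ along $T$. Write $f(\tilde T)=\tilde T'$. For large $j$ we have $c_{T'}\circ f_j=f\circ c_T$ on the preimage of $\supp x_j$. So $F(f_j)x_j$ collapses to $F(f)x$ along $T'$. The last assertion is the case of a finite polyhedron $P/\pi$ of dimension zero.
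\end{proof}

\subsection{Reduction to a monoid}
Fix $n\geq2$. Recall that $A$ has rank $n$ and that $\T_n$ is its endomorphism monoid. We will use that an inclusion of nonempty objects of $\Fin_\pi$ has a retraction.

\begin{lem}\label{lem:monoid}
The functor $F\mapsto F(A)$ is an equivalence from polynomial functors on $\Fin_\pi$ of degree at most $n$ to compacta with a $\T_n$-action. It identifies $F(\emptyset)$ with the fixed set of $\T_n$.
\end{lem}

\begin{proof}
Let $\T_n$ act on a compactum $Y$. For $P\neq\emptyset$, let
\[
F_Y(P)\subset Y^{\Map_\pi(P,A)}
\]
be the set of functions $b\mapsto(ba)y$, where $a\in\Map_\pi(A,P)$ and $y\in Y$. Let $F_Y(\emptyset)\subset Y$ be the fixed set of $\T_n$. A map $f$ acts on functions by $(f\xi)(b)=\xi(bf)$. This is a functor, and $F_Y(A)=Y$. Inclusions induce embeddings: those with nonempty source have retractions, and $F_Y(\emptyset)$ maps to constant functions. If $P$ has rank between $1$ and $n$, then $F_Y(P)$ is a retract of $Y$. For general nonempty $P$ it is a finite union of such retracts. So each $F_Y(P)$ is a compactum, and the degree condition holds.

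Suppose $\xi\in F_Y(P)\cap F_Y(P')$, with $P$ and $P'$ nonempty. If they meet, we argue as in \cite{Trnkova}. Choose a retraction $r:P\cup P'\to P$ with $r(P')\subset P\cap P'$. Then $\xi=r\xi\in F_Y(P\cap P')$. If they are disjoint, $\xi(b)$ depends only on $b|_P$, and also only on $b|_{P'}$, so $\xi$ is constant. Since $\xi(\alpha b)=\alpha\xi(b)$, its value is fixed by $\T_n$. Thus $F_Y$ is polynomial.

Now let $F$ be polynomial of degree at most $n$, and put $Y=F(A)$. Points of $F(\emptyset)$ are fixed by $\T_n$. Conversely, a fixed point is fixed by retractions of $A$ onto two different orbits, so its support is empty. The natural map $x\mapsto(b\mapsto F(b)x)$ therefore sends $F(P)$ onto $F_Y(P)$ for all $P$, using the degree condition when $P\neq\emptyset$.

It remains to show that this map is injective. Let $x\neq x'$ have supports $R,R'\subset P$. If $R=R'$, any $b$ that is injective on $R$ separates them. Otherwise we may assume that some orbit $s\subset R$ is not in $R'$. Since $n\geq2$, there is a map $b:P\to A$ that is injective on $R$ and satisfies $b^{-1}(b(s))=s$. Then $b(s)$ lies in the support of $F(b)x$ but not in that of $F(b)x'$. So $F\cong F_Y$, naturally in $F$.
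\end{proof}

\begin{lem}\label{lem:quotient}
Let $F$ have degree at most $n$, put $Y=F(A)$, and let $K\subset\tilde L$ be a compact set that maps onto $L\neq\emptyset$. Evaluation maps $K^n\times Y$ onto $F(\tilde L)$, and induces a homeomorphism $\tilde L^n\times_{\T_n}Y\to F(\tilde L)$.
\end{lem}

\begin{proof}
Each point lies in some $F(P)$ with $P$ of rank between $1$ and $n$. There is a split surjection $A\to P$ belonging to $K^n$, which proves the first assertion. By compactness, evaluation is then a quotient map. We must show that pairs $(a,y)$ with the same value $x$ are equivalent.

Fix $P\subset\tilde L$ of rank between $1$ and $n$, and maps $i:P\to A$ and $p:A\to P$ with $pi=\id$. If $(a,y)$ has value $x$ and $a(A)\subset P$, then
\[
(a,y)=(p\circ ia,y)\sim(p,F(i)x).
\]
So all pairs with value $x$ and image in $P$ are equivalent. Suppose $x$ has nonempty support. Every pair with value $x$ has image containing this support, so it is equivalent to any fixed pair with value $x$ whose image equals the support. Suppose the support is empty. Then every pair with value $x$ is equivalent to one whose image is a single orbit, and any two orbits lie in a common $P$ of rank at most $2$.
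\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:classification} and \ref{thm:formula}]
By Theorem \ref{thm:general} and Lemma \ref{lem:compute}, actions of degree at most $n$ correspond to polynomial functors on $\Fin_\pi$ of degree at most $n$ on whose values $E$ acts trivially. An element $g\in G$ acts by $F(\tilde g)$. Since $E$ commutes with all $\pi$-maps, the degree condition shows that it acts trivially on every $F(P)$ exactly when it acts trivially on $F(A)$. Lemmas \ref{lem:monoid} and \ref{lem:quotient} now give Theorem \ref{thm:classification}. Theorem \ref{thm:formula} follows by \eqref{eq:degree}.
\end{proof}

\section{Application: changing the manifold, and minimal sets}\label{sec:apps}

\begin{proof}[Proof of Corollary \ref{cor:change}]
Both categories in (1) are equivalent to the category of polynomial functors on $\Fin_\pi$ on which $E$ acts trivially. For (2), write $X=F(\tilde M)$ and apply Lemma \ref{lem:maps}.
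\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:minimal}]
Write $X=|F|$ and fix $p\in M$. Every object of $\C_M$ has a morphism to $\{p\}$, so $Z=F(\{p\})$ is nonempty. By Lemma \ref{lem:strata} and minimality, $X=|F|_0\cup|F|_1$. If $|F|_0$ is nonempty, then $X$ is a point.

Otherwise $X=|F|_1$. The action gives a continuous map $G/H_{\{p\}}\times Z\to X$, and $G/H_{\{p\}}=\tilde M/E$. This descends to a continuous bijection $\tilde M\times_\pi Z\to X$ of compact spaces. A closed $\pi$-invariant subset of $Z$ gives a closed $G$-invariant subset of $X$, so $Z$ is minimal.
\end{proof}

\section{Application: inessential manifolds}\label{sec:essential}

To prove Theorem \ref{thm:essential}, we replace $M$ in the formula for $X$ by a polyhedron of lower dimension. This lowers the dimension of $X$ away from the fixed set. We first show that it loses no covering spaces.

\begin{prop}\label{prop:covers}
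Let $F$ be a polynomial functor on $\Fin_\pi$, and let $\hat X\to X=F(\tilde M)$ be a principal cover with countable group $\Lambda$. For every continuous $\pi$-map $f:\tilde M\to\tilde L$, this cover is the pullback under $F(f)$ of a principal $\Lambda$-cover of $F(\tilde L)$.
\end{prop}

\begin{proof}
For $P\subset\tilde M$ of finite rank, let $\hat F(P)\subset\hat X$ be the preimage of $F(P)$. The space $\Map_\pi(P,\tilde M)$ is a power of $\tilde M$, so it is a simply connected manifold. By homotopy lifting, evaluation lifts uniquely to a continuous map
\begin{equation}\label{eq:lift}
\Map_\pi(P,\tilde M)\times\hat F(P)\to\hat X,\qquad(a,z)\mapsto a\cdot z,
\end{equation}
with $a\cdot z=z$ when $a$ is the inclusion. By uniqueness it is $\Lambda$-equivariant. For $\alpha:P\to P'\subset\tilde M$ and $a:P'\to\tilde M$ we have $a\cdot(\alpha\cdot z)=(a\alpha)\cdot z$. Indeed, both sides lift the same continuous function of $a$, and they agree when $a$ is the inclusion.

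So $\hat F$ is a functor on $\D_M$, and hence on $\Fin_\pi$. Its maps are proper, being maps of principal covers over compact spaces. Adding a point $\infty$ to each value gives a polynomial functor $\hat F^+$ of the same degree. Put $Z_L=\hat F^+(\tilde L)-\{\infty\}$. This is a locally compact Hausdorff space on which $\Lambda$ acts freely, with orbit set $F(\tilde L)$.

Choose $n\geq2$ at least the degree of $F$. By Lemma \ref{lem:quotient} applied to $\hat F^+$, evaluation $K^n\times\hat F(A)\to Z_L$ is a proper, equivariant surjection. It follows that $Z_L\to F(\tilde L)$ is continuous, and that $\Lambda$ acts properly and cocompactly on $Z_L$. Thus $Z_L\to F(\tilde L)$ is a principal cover.

For $L=M$, the identity $Z_M\to\hat X$ is continuous by \eqref{eq:lift}, so it is an isomorphism of principal covers. Finally, $\hat F^+(f)$ restricts to an equivariant map $Z_M\to Z_L$ covering $F(f)$.
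\end{proof}

We use sheaf cohomology \cite{Bredon}. A principal $\Lambda$-cover of $X$ and a class in $H^d(\Lambda;V)$, for a $\Lambda$-module $V$, determine a class in $H^d(X;\mathcal V)$, where $\mathcal V$ is the associated local system. We call these \emph{classes of covers}.

\begin{thm}[Localization to the fixed set]\label{thm:localization}
Suppose $M$ is inessential, $m\geq3$, and $G$ acts on a compactum $X$ of dimension at most $d$. If a class of a cover in degree $d$ restricts to zero on the global fixed set $X^G$, then it is zero.
\end{thm}

\begin{proof}
Write $X=F(\tilde M)$, so that $X^G=F(\emptyset)$. The classifying map of $M$ can be deformed into a finite subcomplex $L$ of a simplicial $K(\pi,1)$ with $\dim L\leq m-1$. It lifts to a $\pi$-map $f:\tilde M\to\tilde L$.

By Proposition \ref{prop:covers}, our class is $F(f)^*u$ for some $u\in H^d(F(\tilde L);\mathcal V)$. Since $F(f)$ is the identity on $F(\emptyset)$, the class $u$ vanishes there. So it comes from $H^d_c(U;\mathcal V)$, where $U=F(\tilde L)-F(\emptyset)$.

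The space $F(T)^\circ$ depends only on $|T|$, and not on whether $T$ lies in $M$ or in $L$. Formula \eqref{eq:dimension} is an equality for $M$, so $m|T|+\dim F(T)^\circ\leq d$ whenever $F(T)^\circ$ is nonempty. The same formula for $L$ gives $\dim U\leq d-1$. Hence $H_c^d(U;\mathcal V)=0$, and $u=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:essential}]
Let $d=\dim N$. Since the action is nontrivial, $d\geq m\geq3$ by \eqref{eq:degree}. If $C$ is a proper closed subset of a connected $d$-manifold $W$, then
\begin{equation}\label{eq:proper}
H^d_c(C;\mathcal V)=0
\end{equation}
for every local system $\mathcal V$ on $W$. Indeed, this group is the cokernel of $H^d_c(W-C;\mathcal V)\to H^d_c(W;\mathcal V)$, and Poincar\'e duality identifies that map with a surjection on $H_0$.

Suppose first that $N$ is closed, and let $c:N\to K$ be its classifying map, where $K$ is a CW model for $K(\pi_1(N),1)$. By Theorem \ref{thm:localization} and \eqref{eq:proper}, the map $c^*$ vanishes in degree $d$ for all coefficients. The only obstruction to deforming $c$ into $K^{(d-1)}$ lies in $H^d(N;\pi_d(K,K^{(d-1)}))$, and by naturality it is pulled back from $K$. So $N$ is inessential.

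Now let $N$ be any connected manifold, and suppose the fixed set contains a ball. Form $W=N\#T^d$ inside this ball. The action extends by the identity to a nontrivial action on $W$, and so to its one-point compactification $X$. The collapse map $X\to T^d$ pulls the top class back to the generator of $H^d(X;\Z/2)=H^d_c(W;\Z/2)$. This is a nonzero class of a cover, and it vanishes on $X^G$ by \eqref{eq:proper}. This contradicts Theorem \ref{thm:localization}.
\end{proof}

\begin{rem}
Theorem \ref{thm:essential} also applies to the extension problem of \cite{Ghys,CM}. Let $W$ be a compact, connected manifold whose boundary $M$ is connected, inessential, and of dimension at least $3$. A section of $\Homeo_0(W)\to\Homeo_0(M)$ gives a nontrivial action on the double of $W$. So there is no section if the double is essential.
\end{rem}

\begin{thebibliography}{99}

\bibitem{Basmanov} V.~N. Basmanov, \emph{Covariant functors of finite degree on the category of Hausdorff compact spaces}, Fundam. Prikl. Mat. 2 (1996), 637--654.

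\bibitem{Bredon} G.~E. Bredon, \emph{Sheaf theory}, second edition, Springer, 1997.

\bibitem{BH} W. Browder and W.-C. Hsiang, \emph{$G$-actions and the fundamental group}, Invent. Math. 65 (1982), 411--424.

\bibitem{Chen} L. Chen, \emph{Actions of homeomorphism groups of manifolds admitting a nontrivial finite free action}, arXiv:1909.12515.

\bibitem{CM} L. Chen and K. Mann, \emph{Structure theorems for actions of homeomorphism groups}, Duke Math. J. 172 (2023); arXiv:1902.05117.

\bibitem{EK} R.~D. Edwards and R.~C. Kirby, \emph{Deformations of spaces of imbeddings}, Ann. of Math. 93 (1971), 63--88.

\bibitem{Ghys} \'E. Ghys, \emph{Prolongements des diff\'eomorphismes de la sph\`ere}, Enseign. Math. 37 (1991), 45--59.

\bibitem{Gromov} M. Gromov, \emph{Filling Riemannian manifolds}, J. Differential Geom. 18 (1983), 1--147.

\bibitem{Hurewicz} W. Hurewicz, \emph{Sur la dimension des produits cart\'esiens}, Ann. of Math. 36 (1935), 194--197.

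\bibitem{Hurtado} S. Hurtado, \emph{Continuity of discrete homomorphisms of diffeomorphism groups}, Geom. Topol. 19 (2015), 2117--2154.

\bibitem{Kupers} A. Kupers, \emph{There is no topological Fulton--MacPherson compactification}, arXiv:2011.14855.

\bibitem{Lurie} J. Lurie, \emph{Higher algebra}, 2017.

\bibitem{Mann} K. Mann, \emph{Automatic continuity for homeomorphism groups and applications}, Geom. Topol. 20 (2016), 3033--3056.

\bibitem{Militon} E. Militon, \emph{Actions of the group of homeomorphisms of the circle on surfaces}, Fund. Math. 233 (2016), 143--172.

\bibitem{Newman} M.~H.~A. Newman, \emph{A theorem on periodic transformations of spaces}, Quart. J. Math. 2 (1931), 1--8.

\bibitem{Rubin} M. Rubin, \emph{On the reconstruction of topological spaces from their groups of homeomorphisms}, Trans. Amer. Math. Soc. 312 (1989), 487--538.

\bibitem{Segal} G. Segal, \emph{Categories and cohomology theories}, Topology 13 (1974), 293--312.

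\bibitem{Shchepin} E.~V. Shchepin, \emph{Functors and uncountable powers of compacta}, Russian Math. Surveys 36:3 (1981), 1--71.

\bibitem{Trnkova} V. Trnkov\'a, \emph{Some properties of set functors}, Comment. Math. Univ. Carolinae 10 (1969), 323--352.

\end{thebibliography}

\end{document}
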